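\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\divisor}{div}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
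\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Abar}{\overline{\CA}}
\newcommand{\Ubar}{\overline{U}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Dcheck}{\check{\mathcal{D}}}
\newcommand{\ssp}{\mathrm{sp}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Superspecial points on subvarieties]
{Superspecial points on subvarieties\\ of the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an irreducible subvariety of dimension $r>0$ of the moduli space of
principally polarized abelian varieties. Its reduction modulo $p$ has $O(p^r)$
superspecial points, and the classical mass formulas show that this order is
attained by many Shimura varieties. We prove a converse: unless $V$ is totally
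geodesic, the number of superspecial points is $O(p^{r-\delta})$ for an explicit
$\delta>0$. If $V$ is totally geodesic, the number is either zero or
$\mu(V)p^r+O(p^{r-1})$, with an explicit $\mu(V)>0$. The estimates are uniform
over subvarieties of bounded degree in characteristic~$p$.

We deduce power-saving bounds for the number of superspecial curves of genus at
least~$4$, and of superspecial hyperelliptic curves of genus at least~$3$. We also
show that a non-modular plane curve contains $O(p^{2/3})$ pairs of supersingular
$j$-invariants, and we turn bounds of Bogo and Li for the supersingular locus of a
Teichm\"uller curve into an asymptotic formula.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\CA$ be the moduli scheme, over $R_0=\ZZ[1/n,\zeta_n]$, of principally
polarized abelian varieties of dimension $g$ with a symplectic level-$n$
structure, where $n\ge3$. Let $V\subseteq\CA_\CC$ be an irreducible closed
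subvariety of dimension $r>0$. An abelian variety in characteristic $p$ is
\emph{superspecial} if it is geometrically isomorphic to a product of
supersingular elliptic curves. For each $p$ there are finitely many superspecial
points on~$\CA$, and it is an old problem to say how many of them lie on the
reduction of~$V$.

For modular curves the answer is the Eichler--Deuring mass formula. There are
similar formulas for $\CA$ itself~\cite{HashimotoIbukiyama,Ekedahl}, for the
families of genus-$2$ curves with extra automorphisms~\cite{IKO}, and for Shimura
curves (see~\cite{TerakadoXueYu}). In all of these cases $V$ is a Shimura variety,
and the answer is a class number of size about~$p^r$. For other $V$ much less is
known. The problem is open for curves of genus $g\ge4$ and for hyperelliptic
curves of genus $g\ge 3$; see~\cite{Kudo} and \cite[Problems 1.1 and 1.2]{Ohashi}.
B\'ezout's theorem gives the upper bound $O(p^r)$ for every $V$, and we know of no
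earlier general improvement on this exponent, even for $r=1$.

In this paper we determine for which $V$ the order $p^r$ can occur. To state the
result we need some terminology.

\begin{definition}
\label{def:specialization}
Choose a finitely generated $R_0$-algebra $R\subset\CC$ and a model
$V_R\subseteq\CA_R$ of~$V$. A \emph{specialization} is a homomorphism
$s\colon R\to k$ to an algebraically closed field of characteristic $p>0$. We
write $V_s$ for the resulting fiber and $V_s^\ssp$ for its set of superspecial
points. A statement holds for \emph{almost all} $s$ if there is a nonzero
$a\in R$ such that it holds whenever $s(a)\ne0$.
\end{definition}

When $V$ is defined over a number field, we are simply excluding finitely many
primes. Recall that $V$ is \emph{weakly special} if it is totally geodesic;
equivalently, $V$ is a Shimura subvariety or a fiber $S_1\times\{y\}$ of a product
Shimura subvariety $S_1\times S_2$, up to finite maps \cite[Theorem~4.3]{Moonen}.

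\begin{theorem}[cf. Theorems~\ref{T:upper} and~\ref{T:mass}]
\label{T:main}
Let $m\ge r$ be the dimension of the smallest weakly special subvariety that
contains~$V$. The following hold for almost all $s$, with implied constants
independent of~$s$.
\begin{enumerate}
\item If $V$ is not weakly special, so that $m>r$, then
\[
\#V_s^\ssp=O(p^{r-\delta}),\qquad\text{where}\quad \delta=\frac{m-r}{r(2m-1)}.
\]
\item If $V$ is weakly special, then either $V_s^\ssp$ is empty or
\[
\#V_s^\ssp=\mu(V)\,p^r+O(p^{r-1}).
\]
Here $\mu(V)>0$ is the degree of $V$ with respect to the Hodge line bundle,
divided by the degree of the compact dual of $V$ in its Pl\"ucker embedding.
\end{enumerate}
\end{theorem}

For a Shimura subvariety the asymptotic formula does hold for a set of primes of
positive density (Corollary~\ref{C:criterion}). Since $R$ may contain
transcendental parameters, the theorem also yields a statement that begins in
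characteristic~$p$: a subvariety of bounded degree with many superspecial points
lifts to a weakly special subvariety in characteristic zero
(Theorem~\ref{T:uniform}).

In Section~\ref{sec:applications} we give three applications. First, we obtain a
power saving in the number of superspecial curves of every genus $g\ge4$, and of
superspecial hyperelliptic curves of every genus $g\ge3$. Second, we show that a
plane curve of bounded degree has $O(p^{2/3})$ points whose coordinates are both
supersingular $j$-invariants, unless it has a modular, horizontal, or vertical
component. Third, we consider the Teichm\"uller curve $W_{13}$. For $p$ inert in
$\QQ(\sqrt{13})$, Bogo and Li~\cite{BogoLi} place the number of its supersingular
points between $3p/4+O(1)$ and $p+O(1)$. We show that it is $p+O(p^{2/3})$.

The equations of the superspecial locus have degree growing with~$p$, but they
come from a solution, the conjugate filtration, of a differential equation that
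does not depend on~$p$. This observation goes back to Igusa~\cite{Igusa}. We
combine it with Stepanov's method of auxiliary functions~\cite{Stepanov}.
Heath-Brown~\cite{HeathBrown} and Ghosh and Ward~\cite{GhoshWard} used that method
to count the roots in $\FF_p$ of truncated solutions of differential equations,
and our exponent $2/3$ for plane curves parallels the bound of Corvaja and
Zannier~\cite{CorvajaZannier} for multiplicative subgroups. As usual, the
difficulty is to show that the auxiliary function is not zero. After setting up
notation in Section~\ref{sec:duals}, we show in Section~\ref{sec:conjugate} that a
single superspecial point forces the $p$-curvature to be nonzero in every
noncompact factor of the monodromy group. The tools are Katz's formula for the
$p$-curvature~\cite{Katz} and a degree argument of a kind familiar from
\cite{Katz,OgusVologodsky}. In Section~\ref{sec:zero} we deduce a zero estimate,
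valid in degrees up to a power of~$p$. The use of differential ideals and Chow
forms there follows Nesterenko's method in characteristic zero~\cite{Nesterenko}.
The two parts of Theorem~\ref{T:main} are proved in Sections~\ref{sec:upper}
and~\ref{sec:mass}, and the uniform statement in Section~\ref{sec:uniform}.

\begin{remark}
Urbanik and Yang~\cite{UrbanikYang} also use the Gauss--Manin connection to study
unlikely intersections with supersingular loci as $p$ varies. Their non-density
theorems concern components of positive dimension, whereas the points counted here
are isolated. Theorem~\ref{T:uniform} may be compared with the mod-$p$
Andr\'e--Oort theorem of Edixhoven and Richard~\cite{EdixhovenRichard}, in which
$p$ is fixed and the special points vary.

We do not determine the true order of $\#V_s^\ssp$ when $V$ is not weakly special,
and we do not expect our $\delta$ to be sharp. For hyperelliptic curves of
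genus~$3$ we prove the bound $O(p^{5-1/55})$, while the expected order is $p^4$
\cite[Expectation~4.6]{OOKYN}.
\end{remark}

\section{The bundle of compact duals}
\label{sec:duals}

In this section we collect the facts from characteristic zero that we will need,
and we transfer them to almost all specializations.

Fix a smooth projective toroidal compactification $\Abar$ of $\CA$ over $R_0$, as
in~\cite{FaltingsChai}. It carries a semiabelian scheme with Hodge bundle $E$, and
a logarithmic de Rham bundle $H$ with an exact sequence
\[
0\to E\to H\to E^\vee\to0.
\]
The Gauss--Manin connection $\nabla$ on $H$ has logarithmic poles and nilpotent
residues along the boundary. It induces the Kodaira--Spencer map
$\theta\colon E\to E^\vee\otimes\Omega^1(\log)$. A \emph{tensor construction} is
a bundle $\CT$ obtained from $H$ by taking duals, sums, tensor products, and
exterior and symmetric powers. We write $\gr\CT$ for the same construction applied
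to $E\oplus E^\vee$. It is graded, with $E$ in degree $1$ and $E^\vee$ in
degree~$0$, and $\theta$ acts on it with degree~$-1$. A subbundle of $\CT$ is
\emph{horizontal} if it is stable under~$\nabla$. We set $W=\bigwedge^gH$, and we
let $\PP(W)$ be the bundle of lines in~$W$.

\begin{notation}
\label{N:U}
Let $U$ be a smooth connected quasi-projective complex variety with a quasi-finite
dominant map to~$V$. Choose a smooth projective compactification $\Ubar$, with
simple normal crossings boundary, such that $U\to\CA_\CC$ extends to
$\Ubar\to\Abar_\CC$. We keep the names $E$, $H$, $W$ for the pullbacks to~$\Ubar$.
Fix $x_0\in U$, and let $G$ be the Zariski closure of the monodromy group acting
on~$H_{x_0}$.
\end{notation}

The principal congruence subgroup of level $n$ is neat, so $G$ is connected and
the local monodromies are unipotent. The group $G$ is semisimple~\cite{HodgeII}
and normal in the generic Mumford--Tate group~\cite{Andre}. As a consequence, the
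period map on the universal cover of $U$ takes values in one orbit of $G(\RR)^+$,
and the image of this orbit in $\CA_\CC$ is the smallest weakly special subvariety
containing $V$ \cite[\S3]{Moonen}. The compact dual of the orbit is the smooth
projective variety
\[
\Dcheck=G(\CC)\cdot[\det E_{x_0}]\subseteq\PP(W_{x_0}),
\]
of dimension~$m$. Write the complex Lie algebra of $G$ as a sum
$\bigoplus\mathfrak g_i$ of simple ideals. We call $i$ \emph{active} if
$\mathfrak g_i$ acts nontrivially on~$\Dcheck$. Choose $j$ such that $\Dcheck$ is
cut out, as a scheme, by the forms of degree $j$ that vanish on it.

The bundle $H$ is Deligne's canonical extension~\cite{DeligneODE} of its
restriction to~$U$. Thus each $\mathfrak g_i$ defines a horizontal subbundle
$\CG_i\subseteq\End H$, and the forms of degree $j$ vanishing on $\Dcheck$ define a
horizontal subbundle $\CI\subseteq\Sym^jW^\vee$. Put $\CG=\bigoplus\CG_i$, and let
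$X\subseteq\PP(W)$ be the subscheme cut out by~$\CI$. The line $\det E$ gives a
section
\[
\eps\colon\Ubar\to X.
\]

We will compute degrees on curves. Embed $\Ubar$ in a projective space, and let
$B$ be the variety of linear subspaces of codimension $r-1$ that are transverse to
$\Ubar$ and to all of its boundary strata. Each point of $B$ gives a smooth
connected projective curve $C\subseteq\Ubar$. We call these curves, and the
corresponding curves on the fibers of a model, \emph{test curves}.

If $R\subseteq R'\subset\CC$ are finitely generated, then almost every
specialization of $R$ extends to~$R'$. We are therefore free to enlarge~$R$, and
we will do so whenever we need finitely many more objects to have flat models.
\emph{All constants below depend only on data defined over $R$, and never on $s$ or
on the choice of a test curve.}

\begin{lemma}
\label{L:spread}
After enlarging $R$, the following hold for every specialization $s$ and every
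test curve $C\subseteq\Ubar_s$.
\begin{enumerate}
\item The morphism $X_s\to\Ubar_s$ is smooth, with connected fibers of
dimension~$m$.
\item The $\CG_i$ commute with one another, and $\CG$ is the annihilator in
$\End H$ of a horizontal section of a tensor construction.
\item At each geometric point of $X_s$, the active $\CG_i$ together span the
tangent space of the fiber. The stabilizer of the point in each active $\CG_i$ is a
nonzero proper subspace.
\item For each $x\in U_s(k)$, the test curves through $x$ cover a dense subset
of~$U_s$.
\item The bundles $\CI|_C$ and $\CG_i|_C$ have degree~$0$. Every nonzero proper
horizontal subbundle of $\CG_i|_C$ has negative degree, and there is no nonzero
horizontal map $\CG_i|_C\to\CG_{i'}|_C$ for $i\ne i'$.
\item For $\CT=\End H$ and for $\CT=\Sym^jW^\vee$, every $\theta$-stable subbundle
of $\gr\CT|_C$ has degree at most~$0$.
\end{enumerate}
\end{lemma}

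\begin{proof}
We first work over~$\CC$. The logarithms of the local monodromies lie in the Lie
algebra of~$G$. Hence the standard analytic trivializations of the canonical
extension make $X$ and the $\CG_i$ constant, which gives (1) and~(3). Statement (2)
is Chevalley's theorem, and (4) follows from Bertini's theorem for the linear
spaces through~$x$.

The map $\pi_1(C\cap U)\to\pi_1(U)$ is surjective for a general test curve by the
Lefschetz theorem~\cite{GoreskyMacPherson}. It is then surjective for all of them,
because they form a topologically locally trivial family over the connected
base~$B$. The $\mathfrak g_i$ are irreducible and pairwise non-isomorphic
representations of~$G$, and a bundle with a logarithmic connection with nilpotent
residues has degree~$0$. This gives~(5). Statement (6) is the semistability of the
Higgs bundle of a variation of Hodge structure with unipotent local
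monodromy~\cite{Simpson}.

Each statement is a constructible condition on a scheme of finite type over~$R$.
For (5) and (6), note that the subsheaves of nonnegative degree in question are
parametrized by finitely many relative Quot schemes over a model of~$B$, on which
stability under $\nabla$ or $\theta$ is a closed condition. The locus where some
statement fails therefore has a constructible image in $\Spec R$ that misses the
generic point, and we remove this image by inverting one element.
\end{proof}

\section{The conjugate filtration}
\label{sec:conjugate}

In this section we fix a specialization $s$ and show that the existence of one
superspecial point ties the conjugate filtration to the group~$G$.

Let $F$ denote absolute Frobenius. We use three standard facts. First, on
$\Abar_k$ there is an exact sequence of vector bundles
\begin{equation}
\label{EQ:conjugate}
0\to F^*E^\vee\to H\to F^*E\to0,
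\end{equation}
horizontal for the canonical connections on the outer terms; see
\cite[\S5]{EkedahlVanderGeer} or \cite[\S6]{GoldringKoskivirta} for its extension
over the boundary. We write $H^c$ for the image of $F^*E^\vee$. The composite
$E\to F^*E$ is induced by the Verschiebung of the semiabelian scheme. Second, a
point $x$ of $\CA_k$ is superspecial if and only if this composite vanishes
at~$x$, that is, if and only if $H^c_x=E_x$ \cite{Oort}. Third, for a family over a
smooth base, the $p$-curvature
$\psi(\partial)=\nabla_\partial^{\,p}-\nabla_{\partial^p}$ is, up to sign, the
composite
\begin{equation}
\label{EQ:Katz}
H\longrightarrow F^*E\xrightarrow{\ F^*\theta(\partial)\ }F^*E^\vee\longrightarrow H
\end{equation}
\cite[Theorem~3.2]{Katz}.

It follows that $H^c$ induces a horizontal filtration on each tensor
construction~$\CT$, the \emph{conjugate filtration}. Its associated graded bundle is
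$F^*\gr\CT$, on which the $p$-curvature induces $\pm F^*\theta$. The line
$\det H^c$ gives a section
\[
\sigma\colon\Ubar_s\to\PP(W),\qquad\text{with}\quad \sigma^*\CO(1)=(\det E)^{\otimes p},
\]
and $U_s^\ssp$ is the set of points of $U_s$ where $\sigma$ and $\eps$ agree.

\begin{lemma}
\label{L:divisible}
On a test curve, every horizontal subbundle of a tensor construction has degree
divisible by~$p$.
\end{lemma}

\begin{proof}
The residues on the subbundle are nilpotent, so its determinant has a connection
without poles. If $f$ is a nonzero rational section of the determinant, then the
residue of $\nabla f/f$ at each point is the order of $f$ there. The residues sum
to zero in~$k$.
\end{proof}

\begin{lemma}
\label{L:strict}
Let $C$ be a test curve, let $\CT$ be $\End H$ or $\Sym^jW^\vee$, and let
$\CS\subseteq\CT|_C$ be a horizontal subbundle of degree~$0$. Let $\CS_l$ be the
graded pieces of the filtration that the conjugate filtration induces on~$\CS$.
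Then each $\CS_l$ is a subbundle of $F^*\gr_l\CT|_C$. If the $p$-curvature of
$\CS$ vanishes, then each $\CS_l$ has degree~$0$.
\end{lemma}

\begin{proof}
The saturation of $\CS_l$ in $F^*\gr_l\CT|_C$ is horizontal, so by Cartier descent
it equals $F^*\CS'_l$ for a subbundle $\CS'_l$ of $\gr_l\CT|_C$. Since $\CS$ is
stable under the $p$-curvature, the sum $\bigoplus\CS'_l$ is stable
under~$\theta$. By Lemma~\ref{L:spread}(6) we have
\[
0=\sum_l\deg\CS_l\le p\sum_l\deg\CS'_l\le0,
\]
so $\CS_l=F^*\CS'_l$ for all~$l$. If the $p$-curvature of $\CS$ vanishes, then
$\theta$ kills each $\CS'_l$. Each $\deg\CS'_l$ is then at most $0$, and their sum
is~$0$.
\end{proof}

\begin{proposition}
\label{P:inX}
If $U_s^\ssp$ is nonempty, then $\sigma$ takes values in~$X_s$.
\end{proposition}

\begin{proof}
We must show that the evaluation map $\CI\to(\det H^c)^{-j}$ is zero. Its target is
the last graded piece of the conjugate filtration on $\Sym^jW^\vee$. By
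Lemma~\ref{L:strict}, its restriction to a test curve is either zero or
surjective. It vanishes at a superspecial point $x$, because $\sigma(x)=\eps(x)$
lies in~$X_s$. Hence it vanishes on every test curve through~$x$, and we conclude
by Lemma~\ref{L:spread}(4).
\end{proof}

Now let $C$ be any test curve, let $K=k(C)$, and let $\partial$ be a nonzero
$k$-derivation of~$K$. The $p$-curvature kills horizontal sections, so
$\psi(\partial)$ lies in the generic fiber $\CG_K$ by Lemma~\ref{L:spread}(2).

\begin{proposition}
\label{P:active}
Suppose that $U_s^\ssp$ is nonempty. Let $\CS\subseteq\CG|_C$ be a horizontal
subbundle such that $\psi(\partial)\in\CS_K$ and $\deg\CS>-p$. Then $\CS$ contains
$\CG_i|_C$ for every active~$i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:divisible} we have $\deg\CS\ge0$. Lemma~\ref{L:spread}(5) says that
$\CG|_C$ is a sum of pairwise non-isomorphic stable connections of degree~$0$, so
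$\CS$ is the sum of some of the $\CG_i|_C$. It is therefore enough to show that
$\psi(\partial)$ has a nonzero component in each active factor.

Suppose that the component in an active $\CG_i$ is zero. The $p$-curvature of
$\End H$ is the commutator with $\psi(\partial)$, so the $p$-curvature of
$\CG_i|_C$ vanishes. By Lemma~\ref{L:strict}, every step of the conjugate
filtration on $\CG_i|_C$ is a horizontal subbundle of degree~$0$, and is thus $0$ or
$\CG_i|_C$. But one of these steps is the stabilizer of $H^c$. By
Proposition~\ref{P:inX} and Lemma~\ref{L:spread}(3), this stabilizer is nonzero and
proper.
\end{proof}

\section{A zero estimate}
\label{sec:zero}

In this section we show that $\sigma$ satisfies no equations of small degree other
than those of~$X_s$. We begin by choosing coordinates.

\begin{notation}
\label{N:coordinates}
Choose a very ample effective divisor $\Theta$ on $\Ubar$ whose complement
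$U^\circ$ lies in $U$ and is so small that the following hold on $U^\circ$: the
bundle $\CI$ is free, the bundle $H$ has a basis whose first $g$ vectors span $E$,
and $\Omega^1$ has a basis $dt_1,\dots,dt_r$. We spread these data out over~$R$.
Let $\partial_1,\dots,\partial_r$ be the dual vector fields. Let
$y=(y_0,\dots,y_M)$ be the resulting coordinates on $W$, numbered so that
$\eps=(1:0:\dots:0)$. For an integer $a\ge1$ put
\[
\CO_a=H^0(\Ubar_s,\CO(a\Theta)),\qquad\text{so that}\quad
\binom{a+r}{r}\le\dim_k\CO_a=O(a^r).
\]
Let $\nu=(\nu_0,\dots,\nu_M)$ be the generator of $\det H^c=F^*\det E^\vee$ on
$U^\circ_s$ obtained by pulling back the given generator of $\det E^\vee$.
\end{notation}

The vector $\nu$ is horizontal. The chosen bases have poles of bounded order
along~$\Theta$, and \eqref{EQ:conjugate} holds on all of $\Ubar_s$. Thus there is a
constant $c$ such that
\begin{equation}
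\label{EQ:degreenu}
\nu_0,\dots,\nu_M\in\CO_{cp}.
\end{equation}

\begin{proposition}
\label{P:zero}
There is a constant $c_0\ge1$ with the following property. Suppose that $U_s^\ssp$
is nonempty. Let $P(y)$ be a form of degree $D\ge1$, with coefficients in $\CO_a$,
that does not vanish identically on $X_s|_{U_s^\circ}$. If $P(\nu)=0$, then
\[
p\le c_0\,(a+D^m)\,D^{m-1}.
\]
\end{proposition}

We give the proof at the end of the section, after two lemmas. Let $C$ be a test
curve that meets $U_s^\circ$, let $K=k(C)$, and let $d_\Theta$ be the degree of
$\Theta|_C$. Put $L_a=H^0(C,\CO(a\Theta)|_C)$. For an integral subvariety
$Y\subseteq\PP^M_K$ of dimension $e$, with closure $\overline Y$ in
$C\times\PP^M$, we define its \emph{height} by
\[
h(Y)=\overline Y\cdot c_1(\CO_{\PP^M}(1))^{e+1}\ge0.
\]
We extend the height and the degree to cycles by linearity.

\begin{lemma}
\label{L:Bezout}
Let $Z\subseteq\PP^M_K$ be smooth and integral, and let $\Lambda$ be a $k$-vector
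space of forms of degree $D$ with coefficients in~$L_a$. Let $Y$ be an irreducible
component, of codimension $b$ in $Z$, of the zero locus of $\Lambda$ on~$Z$. Let
$\ell$ be the length of $\CO_{Z,Y}/(\Lambda)$. Then
\[
\ell\deg Y\le D^b\deg Z
\quad\text{and}\quad
h(Y)\le D^bh(Z)+b\,a\,d_\Theta D^{b-1}\deg Z.
\]
\end{lemma}

\begin{proof}
Set $Z_0=Z$. For $1\le i\le b$, choose $Q_i\in\Lambda$ that vanishes on no
component of $Z_{i-1}$, and let $Z_i$ be the part of the cycle
$Z_{i-1}\cdot\divisor Q_i$ whose components contain~$Y$. The choice is possible
because $k$ is infinite and every component of $Z_{i-1}$ strictly contains~$Y$. The
ring $\CO_{Z,Y}$ is regular, so $Z_b=\ell'Y$, where $\ell'\ge\ell$ is the length of
$\CO_{Z,Y}/(Q_1,\dots,Q_b)$.

On $C\times\PP^M$, the form $Q_i$ is a section of
$\CO(a\Theta)|_C\boxtimes\CO(D)$. The classes of a hyperplane and of a fiber are
nef, so discarding components does not increase intersection numbers with them.
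Therefore
\[
\deg Z_i\le D\deg Z_{i-1}
\quad\text{and}\quad
h(Z_i)\le D\,h(Z_{i-1})+a\,d_\Theta\deg Z_{i-1},
\]
and the lemma follows by induction.
\end{proof}

For $Y$ integral of dimension $e$, let $u=(u_0,\dots,u_e)$ be a tuple of variable
linear forms on~$W_K$. The tuples that have a common zero on $Y$ form an
irreducible hypersurface. Its reduced equation is the \emph{Chow form}
$\Ch_Y\in K[u]$. Each $\eta\in\End W_K$ acts on $K[u]$ as a derivation, namely by
the vector field $u\mapsto(u_i\circ\eta)_i$.

\begin{lemma}
\label{L:Chow}
Let $Y\subseteq\PP^M_K$ be integral and geometrically reduced.
\begin{enumerate}
\item After scaling, the coefficients of $\Ch_Y$ are global sections of a line
bundle $\CM$ on $C$ with $\deg\CM\le h(Y)$.
\item If $\eta\in\End W_{\Kbar}$ preserves the line spanned by $\Ch_Y$, then $\eta$
is tangent to $Y_{\Kbar}$ at a general point of each irreducible component.
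\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $\{\Ch_Y=0\}$ in $C\times(\check\PP^M)^{e+1}$ is the divisor of a
section of $\CM\boxtimes\CO(d_0,\dots,d_e)$, for some $\CM$ and some~$d_i$. The
degree of $\CM$ is the intersection number of this divisor with a curve
$C\times\{u\}$. The divisor is the image of the incidence variety
$\{u_0(y)=\dots=u_e(y)=0\}$ over $\overline Y$, and the pushforward of this variety
has intersection number $h(Y)$ with $C\times\{u\}$. This proves~(1).

For (2) we work over $\Kbar$, where $\Ch_Y$ is still squarefree. Let $Y_0$ be a
component of $Y_{\Kbar}$, and let
\[
\Sigma=\{(y,u): y\in Y_0,\ u_0(y)=\dots=u_e(y)=0\}.
\]
This variety is irreducible, of the same dimension as $\{\Ch_Y=0\}$. Take a general
point $(y,u)$ of $\Sigma$, represent $y$ by a vector, and let $T_y$ be the tangent
space at $y$ of the cone over~$Y_0$. Suppose that $\eta y\notin T_y$. Then
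$(T_y+\Kbar\eta y)/\Kbar y$ has dimension $e+1$, so the $u_i$ have no common
nonzero zero on it. In particular they have none on $T_y/\Kbar y$, so the
projection $(y,u)\mapsto u$ is an immersion at our point. Since the point is
general, the projection maps the tangent space of $\Sigma$ onto that of
$\{\Ch_Y=0\}$. By hypothesis the vector $(u_i\circ\eta)_i$ lies in the latter.
Lifting it, we find $v\in T_y$ with $u_i(\eta y+v)=0$ for all $i$, which is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{P:zero}}]
Choose $x\in U_s^\circ(k)$ such that $P$ does not vanish on the fiber of $X_s$
over~$x$, and let $C$ be a test curve through~$x$. Then $P$ does not vanish on the
smooth integral variety $X_K\subseteq\PP^M_K$. The degree of $X_K$ is that
of~$\Dcheck$, and Lemma~\ref{L:Bezout}, applied to $\PP^M_K$ and a basis of $\CI$,
shows that $h(X_K)=O(1)$.

By Riemann--Roch there is a nonzero rational vector field $\partial$ on $C$ whose
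poles are bounded by a fixed multiple of $\Theta|_C$. The connection extends
$\partial$ to a derivation $\xi$ of $K[y]$ that preserves the degrees of forms. It
takes forms with coefficients in $L_a$ to forms with coefficients in
$L_{a+O(1)}$, where the constant does not depend on $a$ or on the degree. Since
$\nu$ is horizontal, we have $(\xi Q)(\nu)=\partial(Q(\nu))$ for every~$Q$. The
ideal $I(X_K)$ is the saturation of the ideal generated by $\CI_K$, so it is stable
under~$\xi$.

\emph{Step 1: A subvariety of small height.}
Let $\rho=O(D^m)$ be the dimension of the degree-$D$ part of $K[y]/I(X_K)$. The
$K$-span of $P,\xi P,\dots,\xi^{\rho-1}P$ in this space is stable under~$\xi$, and
hence so is the ideal
\[
J=I(X_K)+(P,\xi P,\dots,\xi^{\rho-1}P).
\]
The zero locus of $J$ is a proper subset of~$X_K$. It is nonempty, because it
contains $\nu$ by Proposition~\ref{P:inX} and the assumption $P(\nu)=0$. Let $Y$ be
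an irreducible component, let $\mathfrak p$ be its prime ideal, and let $\ell$ be
the length of $(K[y]/J)_{\mathfrak p}$. The codimension of $Y$ in $X_K$ lies
between $1$ and $m$, and the forms $\xi^iP$ with $i<\rho$ have coefficients in
$L_{a+O(D^m)}$. Lemma~\ref{L:Bezout} gives
\begin{equation}
\label{EQ:small}
\ell\deg Y=O(D^m)\quad\text{and}\quad h(Y)=O\bigl((a+D^m)D^{m-1}\bigr).
\end{equation}
If $p\le\ell\deg Y$ we are done, so assume that $\ell\deg Y<p$.

\emph{Step 2: The Chow form spans a horizontal line.}
The multiplicities of the components of $Y_{\Kbar}$ are powers of $p$ and are at
most $\deg Y$, so $Y$ is geometrically reduced. We claim that $\mathfrak p$ is
stable under~$\xi$. Given $f\in\mathfrak p$, let $q$ be the least integer with
$f^q=0$ in $(K[y]/J)_{\mathfrak p}$. Then $1\le q\le\ell<p$, and
$qf^{q-1}\xi f=0$ in this ring. Thus $\xi f$ is not a unit there, which means that
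$\xi f\in\mathfrak p$.

Extend $\xi$ to $K[y,u]$ by means of the connection, so that $\xi(u_i(y))=0$. The
saturation of $(\mathfrak p,u_0(y),\dots,u_e(y))$ with respect to
$(y_0,\dots,y_M)$ is the prime ideal of the incidence variety, and it is stable
under~$\xi$. Its intersection with $K[u]$ is $(\Ch_Y)$. Hence
$\xi\,\Ch_Y\in K\,\Ch_Y$.

\emph{Step 3: The stabilizer of the Chow form.}
Let $\CS\subseteq\CG|_C$ be the subbundle whose generic fiber consists of the
$\eta\in\CG_K$ that preserve the line $K\,\Ch_Y$. Since this line is horizontal,
$\CS$ is horizontal and $\psi(\partial)\in\CS_K$.

Let $\CM$ be as in Lemma~\ref{L:Chow}(1). In our coordinates, the rule
$\eta\mapsto\Ch_Y\wedge\eta\,\Ch_Y$ defines a map from $\CG|_C$ to a direct sum of
copies of $\CM^{\otimes2}(c'\Theta)$, for a constant~$c'$. Its kernel is~$\CS$. Its
image has bounded rank and lies in a sum of copies of one line bundle of degree
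$O(h(Y)+1)$, so the image has degree at most $O(h(Y)+1)$. Since $\CG|_C$ has
degree~$0$, we obtain
\begin{equation}
\label{EQ:stabilizer}
-\deg\CS\le O(h(Y)+1).
\end{equation}

If $\deg\CS>-p$, then $\CS$ contains every active $\CG_i|_C$, by
Proposition~\ref{P:active}. Lemma~\ref{L:Chow}(2) and Lemma~\ref{L:spread}(3) then
show that $Y$ has dimension $m$, which is false. Therefore $p\le-\deg\CS$, and the
proposition follows from \eqref{EQ:small} and~\eqref{EQ:stabilizer}.
\end{proof}

\section{Subvarieties that are not weakly special}
\label{sec:upper}

In this section we take $U$ to be the smooth locus of $V$, and we prove the first
part of Theorem~\ref{T:main}. Let $Z$ be the set of superspecial points
of~$U_s^\circ$. It is finite, and it is the common zero set of
$\nu_1,\dots,\nu_M$.

\begin{lemma}
\label{L:count}
If a nonzero $f\in\CO_a$ vanishes to order at least $T\ge1$ at every point of $Z$,
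then $\#Z=O(p^{r-1}a/T)$.
\end{lemma}

\begin{proof}
Since $Z$ is finite, a general linear combination of $\nu_1,\dots,\nu_M$ does not
vanish on a given subvariety of $U_s^\circ$ of positive dimension. We can thus
choose such combinations $f_1,\dots,f_{r-1}$ so that $f,f_1,\dots,f_{r-1}$ have
finitely many common zeros on~$U^\circ_s$. Every point of $Z$ is among them, with
intersection multiplicity at least~$T$. By \eqref{EQ:degreenu} and B\'ezout's
inequality for isolated points \cite[Chapter~12]{Fulton}, we have
$T\cdot\#Z\le a\,(cp)^{r-1}\,\Theta^r$.
\end{proof}

\begin{corollary}
\label{C:trivial}
For every closed subvariety $V'\subseteq\CA_\CC$ and almost all $s$, we have
$\#(V')_s^\ssp=O(p^{\dim V'})$.
\end{corollary}

\begin{proof}
We may assume that $V'$ is irreducible of positive dimension. Apply
Lemma~\ref{L:count} to $V'$, with $T=1$ and with $f$ a nonzero element of
$\{\nu_1,\dots,\nu_M\}$. The complement of $U^\circ$ is handled by induction on the
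dimension.
\end{proof}

\begin{theorem}
\label{T:upper}
Suppose that $m>r$. Then for almost all $s$ we have
\[
\#V_s^\ssp=O(p^{r-\delta}),\qquad\text{where}\quad\delta=\frac{m-r}{r(2m-1)}.
\]
\end{theorem}

\begin{proof}
Since $\delta<1$, Corollary~\ref{C:trivial} shows that it is enough to bound~$\#Z$.
We may assume that $Z$ is nonempty and that $p$ is large. Set
\[
D=\bigl\lfloor(p/3c_0)^{1/(2m-1)}\bigr\rfloor
\quad\text{and}\quad
T=\bigl\lfloor\kappa D^{m/r}\bigr\rfloor,
\]
where $\kappa\in(0,1]$ is a constant to be chosen. Note that $T\le D^m<p$.

Let $\xi_1,\dots,\xi_r$ be the commuting derivations on forms in $y$ that the
connection attaches to $\partial_1,\dots,\partial_r$. Each takes forms with
coefficients in $\CO_a$ to forms with coefficients in $\CO_{a+O(1)}$. Choose $m+1$
of the coordinates $y_i$ that are algebraically independent on the cone over the
generic fiber of~$X_s$. We look for a nonzero form $P$ of degree $D$ in these
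coordinates, with coefficients in $\CO_T$, such that
\begin{equation}
\label{EQ:conditions}
(\xi^\alpha P)(1,0,\dots,0)=0\qquad\text{for all multi-indices $\alpha$ with $|\alpha|<T$.}
\end{equation}
The space of forms has dimension at least $T^rD^m/(r!\,m!)$ over~$k$. There are at
most $T^r$ multi-indices, and for each of them the left side of
\eqref{EQ:conditions} lies in $\CO_{O(T)}$. So we are imposing at most $c_1T^{2r}$
linear conditions, for a constant~$c_1$. If we choose $\kappa$ with
$c_1\kappa^r<1/(r!\,m!)$, then a nonzero solution $P$ exists.

By the choice of coordinates, $P$ does not vanish identically on~$X_s|_{U_s^\circ}$.
Moreover
\[
c_0(T+D^m)D^{m-1}\le2c_0D^{2m-1}<p,
\]
so Proposition~\ref{P:zero} shows that $f=P(\nu)$ is not zero. By
\eqref{EQ:degreenu} we have $f\in\CO_{cpD+T}$.

Let $x\in Z$. Then $\nu(x)$ is a multiple of $(1,0,\dots,0)$. Since $\nu$ is
horizontal, we have $\partial^\alpha f=(\xi^\alpha P)(\nu)$, and
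\eqref{EQ:conditions} shows that this function vanishes at $x$ whenever
$|\alpha|<T$. As $T<p$, it follows that $f$ vanishes to order at least $T$ at~$x$.
Lemma~\ref{L:count} now gives
\[
\#Z=O(p^rD/T)=O(p^rD^{1-m/r})=O(p^{r-\delta}).\qedhere
\]
\end{proof}

\begin{remark}
\label{R:delta}
For fixed $r$ the exponent $\delta$ increases with~$m$, so we always have
$\delta\ge1/(r(2r+1))$. For a curve the bound reads $O(p^{m/(2m-1)})$, which is at
most $O(p^{2/3})$.
\end{remark}

\section{Weakly special subvarieties}
\label{sec:mass}

In this section we assume that $V$ is weakly special, and we count its superspecial
points by intersecting the sections $\sigma$ and~$\eps$. For $V=\CA_\CC$,
intersection-theoretic computations of this kind are due to van der Geer and
Ekedahl~\cite{vanderGeer,EkedahlVanderGeer}.

The preimage of $V$ in the Siegel space is a locally finite union of totally
geodesic submanifolds. The normalization of $V$ is therefore smooth, and it is
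finite and unramified over~$\CA_\CC$. We take it to be~$U$. The line bundle
$\det E$ is pulled back from an ample bundle on the Satake compactification, so
the number
\[
\mu(V)=\frac{1}{\deg\Dcheck}\int_{\Ubar}c_1(\det E)^r
\]
is positive.

\begin{lemma}
\label{L:linear}
Let $Y$ be a smooth projective complex variety and let $\Gamma\subseteq Y$ be a
subvariety, both with models over~$R$. For almost all $s$, and for every effective
cycle $\Gamma'$ on $Y_s$ of complementary dimension, we have
$\Gamma_s\cdot\Gamma'=O(\deg\Gamma')$.
\end{lemma}

\begin{proof}
By resolving $\CO_\Gamma$ and twisting, we can write the class of $\Gamma$ as a
rational polynomial in the Chern classes of globally generated vector bundles. This
expression spreads out over~$R$. Products of Schur classes of globally generated
bundles are nonnegative on effective cycles \cite[Example~12.1.7]{Fulton}, and
$c_1^i-c_i$ is a sum of Schur classes. Hence the value of each monomial on
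$\Gamma'$ lies between $0$ and the value of the corresponding monomial in first
Chern classes, which is $O(\deg\Gamma')$.
\end{proof}

\begin{theorem}
\label{T:mass}
Suppose that $V$ is weakly special. For almost all $s$, either $V_s^\ssp$ is empty
or $\#V_s^\ssp=\mu(V)p^r+O(p^{r-1})$.
\end{theorem}

\begin{proof}
The map $U\to V$ is surjective and birational, so by Corollary~\ref{C:trivial} we
may count $U_s^\ssp$ instead. Suppose that this set is nonempty. By
Proposition~\ref{P:inX}, both $\sigma$ and $\eps$ are sections of $X_s$, which is
smooth and projective of dimension~$2r$.

The two sections meet along the zero scheme of the map $\beta\colon E\to H/H^c$.
Since $U$ is proper over $\CA$, every boundary point of $\Ubar_s$ maps to the
boundary of~$\Abar$. The semiabelian variety there contains a nontrivial torus, so
$\beta$ does not vanish. At a superspecial point $x$ we have $H^c_x=E_x$, and $H^c$
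is horizontal. The derivative of $\beta$ along a tangent vector $v$ at $x$ is
therefore the Kodaira--Spencer map $\theta(v)$. This is nonzero for $v\ne0$,
because $U_s\to\CA_k$ is unramified. (This is Igusa's argument~\cite{Igusa}.) Thus
the sections meet transversally, and
\[
\#U_s^\ssp=\sigma(\Ubar_s)\cdot\eps(\Ubar_s).
\]

We return to characteristic zero, and we write $\lambda=c_1(\CO_X(1))$. The generic
fiber of $X\to\Ubar$ is geometrically a flag variety, so its zero-cycles of degree
$0$ are torsion modulo rational equivalence. By the localization sequence, there is
a relation
\begin{equation}
\label{EQ:class}
[\eps(\Ubar)]=\frac{\lambda^r}{\deg\Dcheck}+\sum_iq_i[\Gamma_i]
\qquad\text{in }\CH_r(X)_\QQ,
\end{equation}
in which the $\Gamma_i$ are subvarieties that do not dominate~$\Ubar$. Let $S_i$ be
a resolution of the image of $\Gamma_i$ in $\Ubar$, and let $\widetilde\Gamma_i$ be
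the strict transform of $\Gamma_i$ in the smooth projective variety
$X\times_{\Ubar}S_i$. We spread out these varieties and the
relation~\eqref{EQ:class}.

Because $\sigma^*\lambda=p\,c_1(\det E)$, the first term of \eqref{EQ:class} has
intersection number $\mu(V)p^r$ with $\sigma(\Ubar_s)$. Let $\sigma_i$ be the
section over $S_{i,s}$ induced by~$\sigma$. Gysin maps commute with proper
pushforward \cite[Theorem~6.2]{Fulton}, so
\[
\Gamma_{i,s}\cdot\sigma(\Ubar_s)=\widetilde\Gamma_{i,s}\cdot\sigma_i(S_{i,s}).
\]
On $X\times_{\Ubar}S_i$, fix an ample class that is the sum of $\lambda$ and a class
from~$S_i$. With respect to it, the degree of $\sigma_i(S_{i,s})$ is
$O(p^{\dim S_i})=O(p^{r-1})$. Lemma~\ref{L:linear} completes the proof.
\end{proof}

\begin{corollary}
\label{C:criterion}
Let $V$ be defined over a number field. If $\#V_s^\ssp/p^r$ does not tend to $0$ as
$p\to\infty$, then $V$ is weakly special. If $V$ is a Shimura subvariety, then
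$\#V_s^\ssp=\mu(V)p^r+O(p^{r-1})$ for all $s$ above a set of primes of positive
density.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{T:upper}. For the second, choose a CM
point $x$ of $V$, and a Galois CM field that contains every factor of its CM
algebra. Consider the large primes $p$ whose Frobenius in this field is complex
conjugation. At the reduction of $x$, the space $H$ is a sum of eigenlines for the
CM algebra, and $E$ is the sum of those in the CM type~$\Phi$. The characters of
$H/E$ form the conjugate type, so those of $H^c=F^*(H/E)$ form $\Phi$ again. Thus
$H^c=E$, the set $V_s^\ssp$ is nonempty, and Theorem~\ref{T:mass} applies.
\end{proof}

\section{Subvarieties of bounded degree}
\label{sec:uniform}

In this section we drop the assumption that $V$ comes from characteristic zero. We
measure degrees in a fixed projective embedding of $\Abar$ over~$R_0$.

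\begin{theorem}
\label{T:uniform}
For every $d$ there is a constant $c(g,n,d)$ with the following property. Let $k$
be an algebraically closed field of characteristic $p$ over $R_0$, and let
$V\subseteq\CA_k$ be an irreducible closed subvariety of dimension $r>0$ and degree
at most~$d$. If
\[
\#V^\ssp>c(g,n,d)\,p^{\,r-1/(r(2r+1))},
\]
then $V$ is a specialization of a flat model of a weakly special subvariety
of~$\CA_\CC$.
\end{theorem}

\begin{proof}
Every such $V$ is cut out, as a set, by forms of degree~$d$. It is therefore a fiber
of one family of closed subsets of $\CA$, parametrized by a scheme $S$ of finite
type over~$R_0$. By Noetherian induction it suffices to show that every integral
closed subscheme $S'\subseteq S$ has a dense open subset over which the statement
holds with some constant.

If $S'$ has positive characteristic, then $p$ is fixed and $\#V^\ssp$ is bounded.
Otherwise, choose a dense affine open subset $\Spec R$ of $S'$ and embed $R$ in
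$\CC$ over~$R_0$. Let $V_1,\dots,V_l$ be the irreducible components of the complex
fiber. After enlarging $R$, they have flat models with geometrically integral
fibers whose union is the given family. For almost all $s$, if the fiber at $s$ is
irreducible then it is one of the $V_{i,s}$. Either $V_i$ is weakly special, or
Theorem~\ref{T:upper} and Remark~\ref{R:delta} provide the constant.
\end{proof}

\section{Applications to curves and to supersingular invariants}
\label{sec:applications}

\subsection{Superspecial curves}
A smooth projective curve is superspecial if its Jacobian is. We count such curves
up to isomorphism over $\overline{\FF}_p$.

\begin{theorem}
\label{T:curves}
For fixed $g\ge4$, the number of superspecial curves of genus $g$ in characteristic
$p$ is
\[
O(p^{3g-3-\delta}),\qquad\text{where}\quad\delta=\frac{(g-2)(g-3)}{6(g-1)(g^2+g-1)}.
\]
For fixed $g\ge3$, the number of superspecial hyperelliptic curves of genus $g$ is
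\[
O(p^{2g-1-\delta}),\qquad\text{where}\quad\delta=\frac{(g-1)(g-2)}{2(2g-1)(g^2+g-1)}.
\]
\end{theorem}

\begin{proof}
Curves lift to characteristic zero, and for odd $p$ hyperelliptic curves lift to
hyperelliptic curves. By Torelli's theorem it is enough to bound $\#V_s^\ssp$, where
$V$ is a component of the closure in $\CA_\CC$ of the locus of Jacobians or of
hyperelliptic Jacobians. Here $r=3g-3$ or $r=2g-1$. In both cases the monodromy is
Zariski dense in $\operatorname{Sp}_{2g}$ \cite{ACampo}, so $m=g(g+1)/2$. Now apply
Theorem~\ref{T:upper}.
\end{proof}

\subsection{Supersingular \texorpdfstring{$j$}{j}-invariants}
Let $\Sigma_p\subseteq\FF_{p^2}$ be the set of supersingular $j$-invariants, so that
$\#\Sigma_p=p/12+O(1)$. Let $\Phi_N$ be the $N$th modular polynomial.

\begin{theorem}
\label{T:j}
For $g\ge2$ and $d\ge1$ there is a constant $c(g,d)$ with the following property.
Let $Z\subseteq\bA^g$ be an irreducible curve of degree at most $d$ over an
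algebraically closed field of characteristic~$p$. Suppose that no coordinate is
constant on $Z$, and that no $\Phi_N(x_i,x_{i'})$ with $i\ne i'$ and $N\le c(g,d)$
vanishes on~$Z$. Then
\[
\#(Z\cap\Sigma_p^{\,g})\le c(g,d)\,p^{\,g/(2g-1)}.
\]
\end{theorem}

\begin{proof}
As in the proof of Theorem~\ref{T:uniform}, it suffices to treat almost all
specializations of one irreducible complex curve~$Z$. If a coordinate is constant
on $Z$, or if some $\Phi_N(x_i,x_{i'})$ vanishes on $Z$, then the same is true of
its specializations, and we take $c(g,d)\ge N$. Otherwise $Z$ lies in no proper
weakly special subvariety of $Y(1)^g$, because every such subvariety satisfies a
relation of one of these two kinds. Pull $Z$ back to $Y(3)^g$, and map each
component to $\CA$, with $n=3$, by taking the product of the elliptic curves. The
images have $r=1$ and $m=g$. The maps involved have fibers of bounded size, so the
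bound follows from Theorem~\ref{T:upper}.
\end{proof}

\begin{corollary}
\label{C:sumproduct}
We have $\#(\Sigma_p+\Sigma_p)\gg p^{4/3}$ and
$\#(\Sigma_p\cdot\Sigma_p)\gg p^{4/3}$.
\end{corollary}

\begin{proof}
For large $p$, the polynomials $\Phi_N$ with $N\le c(2,2)$ are absolutely
irreducible modulo~$p$, and only $\Phi_1=x_1-x_2$ has degree $1$ in each variable.
So Theorem~\ref{T:j} applies to the curves $x_1+x_2=a$, and to the curves
$x_1x_2=a$ with $a\ne0$. Each of them contains $O(p^{2/3})$ of the $\gg p^2$ pairs
of nonzero elements of~$\Sigma_p$.
\end{proof}

\subsection{Curves on Hilbert modular surfaces}
Consider the Hilbert modular surface of a real quadratic field, reduced modulo an
unramified prime~$p$. Its non-ordinary locus is the union of the divisors $D_1$ and
$D_2$ of the two partial Hasse invariants, and $D_1\cap D_2$ is the superspecial
locus. The supersingular locus is $D_1\cup D_2$ if $p$ is inert, and $D_1\cap D_2$
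if $p$ is split; see \cite[\S1]{BogoLi}.

Let $Y$ be an irreducible curve on the surface, defined over a number field, that
is not totally geodesic. Applying Theorem~\ref{T:upper} to the corresponding curves
in $\CA$, we find that the reduction $Y_s$ has $O(p^{2/3})$ points on
$D_1\cap D_2$. Hence, when $Y_s$ is generically ordinary,
\[
\#\bigl(Y_s\cap(D_1\cup D_2)\bigr)=\#(Y_s\cap D_1)+\#(Y_s\cap D_2)+O(p^{2/3}).
\]

\begin{example}
The Teichm\"uller curve $W_{13}$ lies on the Hilbert modular surface of
$\QQ(\sqrt{13})$ and is not totally geodesic~\cite{McMullen}. For inert $p$, Bogo and
Li~\cite{BogoLi} show that its reduction has $p/4+O(1)$ points on one of the two
divisors and $3p/4+O(1)$ points on the other. It follows that $W_{13}$ has
$p+O(p^{2/3})$ supersingular points when $p$ is inert. When $p$ is split, it has
$O(p^{2/3})$ of them.
\end{example}

\end{document}
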